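\documentclass{article}
\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\fa{{\mathfrak a}}
\def\cE{{\mathcal E}}
\def\cV{{\mathcal V}}
\def\cL{{\mathcal L}}
\def\cH{{\mathcal H}}
\def\bc{{\mathbf c}}
\def\ov{\overline}
\def\la{\langle}
\def\ra{\rangle}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\sect}[1]{\bigskip\noindent{\bf\large #1}\nopagebreak\medskip}
\newcommand{\punkt}[1]{\medskip{\bf #1}}

\begin{document}

\begin{center}\Large\bf
Plancherel formula and discrete series\\
for pseudo-Riemannian real forms\\
of the Heckman--Opdam system
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sc Abstract.} {\small
A signature of a root system defines a real form of the Heckman--Opdam hypergeometric system, with potentials $\sinh^{-2}$ and $\cosh^{-2}$. We prove its Plancherel formula for every reduced root system, every signature and all positive multiplicities $k$. Square integrable joint eigenfunctions exist only if the Weyl group contains $-1$. In types $A$, $D$, $E$ we find all their parameters. They occur for $A_1$, $D_{2n}$, $E_7$, $E_8$ and one class of signatures, have multiplicity one, and are the points of a shifted weight lattice in the alcove of level $k$.}

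\sect{\S1. Motivation and formulation of results.}

\punkt{1.1. Real forms of the hypergeometric operator.}
On a half-line ending at a singular point, the hypergeometric operator is diagonalized by Weyl's index transform. Neretin \cite{Ner} diagonalized it on the line $\Re z=1/2$, where he found a continuous spectrum of multiplicity 2 and finitely many eigenvalues. The first problem belongs to Riemannian symmetric spaces of rank one. The second was posed with pseudo-Riemannian spaces in mind.

In higher rank, the first problem was solved by Opdam \cite{Op1}; for negative multiplicities see \cite{Op2}, \cite{HOS}. The pseudo-Riemannian contours are given by the signatures of Oshima and Sekiguchi \cite{OSe}. Solutions on these contours and their connection formulas were studied by Heckman (\cite{HS}, Part III) and by Oshima and Shimeno \cite{OSh}. For the few multiplicities that come from groups, the spectral decomposition is covered by the theory of van den Ban--Schlichtkrull \cite{BS} and Delorme \cite{Del}. We know of no published spectral theorem for general multiplicities in rank greater than one.

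We prove such a theorem. It has the shape of Harish-Chandra's Plancherel theorem, and it contains discrete series that do not appear at the group values of the multiplicities.

\punkt{1.2. Notation.}
Let $R$ be a reduced root system spanning a Euclidean space $\fa$, with Weyl group $W$, root lattice $Q$, weight lattice $P$ and positive chamber $C_+$. Write $\lambda_\alpha=\la\lambda,\alpha^\vee\ra$ and $e^\mu(x)=e^{\la\mu,x\ra}$; the form $\la\cdot,\cdot\ra$ on $\fa_{\mathbb C}$ is bilinear. Fix $W$-invariant numbers $k_\alpha>0$ and a {\it signature}, that is, a homomorphism $\epsilon:Q\to\{\pm1\}$. A root is {\it compact} if $\epsilon(\alpha)=1$. The reflections in compact roots generate a group $W_\epsilon$; let $X$ be one of its chambers. Put
$$
u_\alpha=\frac{e^\alpha+\epsilon(\alpha)}{e^\alpha-\epsilon(\alpha)},\qquad
\delta=\prod_{\alpha>0}\bigl|e^{\alpha/2}-\epsilon(\alpha)e^{-\alpha/2}\bigr|^{k_\alpha},
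$$
$$
H=-\Delta+\frac14\sum_{\alpha>0}k_\alpha(k_\alpha-1)|\alpha|^2(u_\alpha^2-1).
$$
Thus a compact root contributes $\sinh^{-2}(\la\alpha,x\ra/2)$, and a noncompact root contributes $-\cosh^{-2}(\la\alpha,x\ra/2)$.

Choose $y$ with $\epsilon(\alpha)=e^{\pi i\la\alpha,y\ra}$. Restrict the Heckman--Opdam operators to $\fa+\pi iy$ and conjugate them by $\delta$. We get commuting differential operators $D_p$, indexed by the $W$-invariant polynomials $p$. Deep in each chamber $D_p$ tends to $p(\partial)$, and $D_p=-H$ for $p(\lambda)=\la\lambda,\lambda\ra$.

A function is {\it regular} if it is $\delta$ times a smooth $W_\epsilon$-invariant function. Let $\cE(\lambda)$ be the space of regular solutions of
\begin{equation}
D_pf=p(\lambda)f\qquad\text{for all }p.\tag{1.1}
\end{equation}
Nonzero elements of $\cE(\lambda)\cap L^2(X)$ are {\it discrete eigenfunctions}, and $\lambda$ is then a {\it discrete parameter}. For $R=A_1$, $\epsilon(\alpha)=-1$, this is the problem of \cite{Ner} with parameters $(k-1/2,\,0)$.

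The root hyperplanes cut $\fa$ into relatively open {\it faces}, from $\{0\}$ to the chambers. For a face $F$, let $\fa_F$ be its span and $\fa^F$ the orthogonal complement; write $x=x^F+x_F$. The root system $R_F=R\cap\fa^F$ inherits $k$ and $\epsilon$. Its Weyl group, chamber and eigenspaces are denoted by $W_F$, $X^F$, $\cE_F$.

\punkt{1.3. Outgoing waves.}
Call $\lambda$ {\it Hermitian} if $-\ov\lambda\in W\lambda$. Let $\lambda$ be Hermitian, let $\nu=\Im\lambda$, and let $F$ be the face containing $\nu$. The stabilizer of $\nu$ is $W_F$, so $\Re\lambda\in\fa^F$.

As $x_F$ goes to infinity in $F$, a function $f\in\cE(\lambda)$ expands in exponentials (see 2.2). The coefficient of $e^{i\nu}$ is a function $f_\nu\in\cE_F(\Re\lambda)$. We call it the {\it outgoing wave} of $f$ at $\nu$. Replacing $\lambda$ by $w\lambda$, we get an outgoing wave at each point of $W\nu$.

\smallskip
{\sc Proposition 1.1.} {\it The outgoing waves at the points of $W\nu\cap\ov X$ can be prescribed arbitrarily, and they determine $f\in\cE(\lambda)$.}

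\smallskip
{\sc Theorem 1.2.} {\it Discrete parameters are real and Hermitian. They can exist only if $-1\in W$.}

\punkt{1.4. Plancherel formula.}
For each face $F\subset\ov X$, choose a maximal orthonormal system $B_F\subset L^2(X^F)$ of discrete eigenfunctions of $R_F$. For a chamber, $B_F=\{1\}$. Let $a\in B_F$ have the parameter $\lambda_a$, and let $\nu\in F$. Denote by
$$
E(a,\nu)\in\cE(\lambda_a+i\nu)
$$
the function with outgoing wave $a$ at $\nu$ and zero outgoing waves at the other points of $W\nu\cap\ov X$. For $F=\{0\}$ it is $a$ itself. For a chamber it is an explicit combination of Harish-Chandra series, see (4.2).

\smallskip
{\sc Theorem 1.3.} a) {\it The operators $D_p$ with $p(\lambda)=\ov{p(-\ov\lambda)}$ are essentially self-adjoint on compactly supported regular functions, and they commute strongly.}

b) {\it The transform $\widehat\psi(a,\nu)=\int_X\psi\,\ov{E(a,\nu)}\,dx$ extends from compactly supported functions to a unitary operator
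$$
L^2(X)\ \longrightarrow\ \bigoplus_{F\subset\ov X}\ \bigoplus_{a\in B_F}L^2\Bigl(F,\frac{d\nu}{(2\pi)^{\dim F}}\Bigr).
$$
It takes $D_p$ to multiplication by $p(\lambda_a+i\nu)$. For almost all $\nu$, the function $E(a,\nu)$ is polynomially bounded.}

\smallskip
By Theorem 1.2, a face contributes only if $\fa_F$ is the fixed space of an involution in $W$. So involutions index the series here, as Cartan subgroups do for a real reductive group.

\punkt{1.5. Discrete series.}
Let $R$ be simply laced and $k$ constant. A signature is {\it principal} if it is $W$-conjugate to the one that equals $-1$ on all simple roots.

For $R=D_{2n}$, $E_7$, $E_8$ define $\varkappa\in P$ as follows. Its values $\varkappa_\alpha$ on simple roots are $\pm1$, they alternate along the Dynkin diagram, and the value at the branch node is $-1$. For $A_1$ put $\varkappa_\alpha=1$. For a reducible system, add the vectors of the components.

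\smallskip
{\sc Theorem 1.4.} {\it Let $R$ be simply laced and $k>0$. A point $\lambda\in\ov C_+$ is a discrete parameter if and only if

{\rm(i)} all components of $R$ are of types $A_1$, $D_{2n}$, $E_7$, $E_8$;

{\rm(ii)} the signature is principal;

{\rm(iii)} $\lambda\in k\varkappa+P$ and $0<\lambda_\alpha<k$ for all $\alpha>0$.

\noindent The discrete eigenfunction is then unique up to a factor.}

\smallskip
Theorems 1.3 and 1.4 give the entire joint spectrum, with multiplicities, in types $A$, $D$, $E$.

\punkt{1.6. Examples.}
a) Let $R$ be irreducible with Coxeter number $h$, and assume (i), (ii). The discrete series is in bijection with the dominant weights of level at most $\lfloor k\rfloor-h/2$ if $k\notin\Z$, and at most $k-h$ if $k\in\Z$. For $E_8$ it exists exactly for non-integer $k>15$ and integer $k\ge30$. In types $D$, $E$ it is empty at the group values $k=1/2,\,1$.

b) Type $A$ describes $p$ particles and $q$ antiparticles on a line. This is the sinh--cosh model of Sutherland and R\"omer \cite{SR}; for the classical theory see \cite{Rui}. For all $k>0$ the only bound clusters are particle--antiparticle pairs, and the scattering states of pairs and single particles are complete. A series with $r$ pairs has multiplicity $\binom{p+q-2r}{p-r}$.

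\smallskip
{\sc Remark.} We do not list the discrete parameters for $B_n$, $C_n$, $F_4$, $G_2$, and we do not treat nonreduced systems. Nor do we give closed formulas for the discrete eigenfunctions.

\punkt{1.7. Plan of the paper.}
Proposition 1.1 is proved in \S2, Theorem 1.3 in \S3, Theorem 1.2 in \S\S3--4, and Theorem 1.4 in \S5.

Several methods are adapted from representation theory. These are the expansions of Casselman--Mili\v ci\'c \cite{CM}, the geometric lemma of Langlands, the approach to Plancherel formulas through asymptotics and scattering \cite{Ber}, \cite{SV}, and Zuckerman's translation principle \cite{Zuc}.

\sect{\S2. Eigenfunctions and their asymptotics.}

\punkt{2.1. The first order system.}
Let $\widetilde X$ be the disjoint union of copies of $\fa$ indexed by the cosets $wW_\epsilon$. The copy $wW_\epsilon$ carries the signature $\epsilon\circ w^{-1}$, and $W$ acts on both the index and the point. Regular functions are the $W$-invariants in $\delta\,C^\infty(\widetilde X)$. This space is preserved by
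\begin{equation}
S_\xi=\partial_\xi-\tfrac12\sum_{\alpha>0}k_\alpha\la\alpha,\xi\ra u_\alpha s_\alpha,\qquad
T_\xi=S_\xi-\tfrac12\sum_{\alpha>0}k_\alpha\la\alpha,\xi\ra s_\alpha.\tag{2.1}
\end{equation}
The Cherednik operators $T_\xi$ commute, and $D_p$ is the restriction of $p(T)$ to invariants \cite{Op1}. These are algebraic identities, so the shift by $\pi iy$ does not affect them.

Divide the graded Hecke algebra, generated by $W$ and the $T_\xi$, by the left ideal generated by all $w-1$ and $p(T)-p(\lambda)$. As a $W$-module the quotient is the regular representation. A local solution $f$ of (1.1), extended by $W$-invariance, defines a functional $Y(x):A\mapsto(Af)(x)$ on the quotient. By (2.1),
\begin{equation}
\partial_\xi Y=\Bigl(M_\xi+\tfrac12\sum_{\alpha>0}k_\alpha\la\alpha,\xi\ra u_\alpha\sigma_\alpha\Bigr)Y.\tag{2.2}
\end{equation}
Here $\sigma_\alpha$ is the action of $s_\alpha$, and the $W$-equivariant matrices $M_\xi$ are polynomial in $(\lambda,k)$. The system (1.1) has rank $|W|$ \cite{HS}, so it is equivalent to (2.2). This is its Knizhnik--Zamolodchikov form \cite{Che}. Below, $k$ may vary in a small complex neighbourhood of its value.

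\smallskip
{\sc Lemma 2.1.} {\it The spaces $\cE(\lambda)$ form a holomorphic bundle of rank $|W:W_\epsilon|$ over the space of parameters $(\lambda,k)$.}

\smallskip
{\sc Proof.} We follow the argument of \cite{Op1} for $\epsilon=1$. For $Z=Y/\delta$, the system (2.2) reads $\nabla_\xi Z=0$, with a flat connection $\nabla$. The radial derivative $\nabla_{\rm rad}=\sum x_j\nabla_j$ has analytic coefficients on $\fa$, and
$$
\nabla_{\rm rad}=\sum x_j\partial_j+B+O(x),\qquad B=\sum_{\alpha>0,\ \epsilon(\alpha)=1}k_\alpha(1-\sigma_\alpha).
$$
The eigenvalues of $B$ have nonnegative real parts, and $\ker B$ is the space of $W_\epsilon$-invariants. Hence smooth solutions of $\nabla_{\rm rad}Z=0$ correspond bijectively to the values $Z(0)\in\ker B$. They are analytic, $W_\epsilon$-equivariant, and holomorphic in the parameters.

For such $Z$, the function $\nabla_\xi Z$ is analytic by equivariance. By flatness it is annihilated by $\nabla_{\rm rad}+1$, so its Taylor series is zero. Conversely, a regular $f$ gives a smooth $Z$. \hfill$\square$

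\punkt{2.2. Exponents.}
Let $F$ be a face of a chamber $C$. Put $\tau_j=e^{-\la\alpha_j,x_F\ra}$, where $\alpha_j$ runs over the simple roots of $C$ outside $R_F$. The equations (2.2) with $\xi\in\fa_F$ contain no $u_\alpha$ with $\alpha\in R_F$. They have logarithmic poles at $\tau_j=0$, their residues do not depend on $x^F$, and their coefficients are analytic in $(x^F,\tau)$.

By the theory of regular singularities (\cite{CM}, Appendix), a function $f\in\cE(\lambda)$ is therefore a finite sum of terms $e^\zeta q(x_F)g(x^F,\tau)$, for bounded $x^F$ and small $\tau$. Here $q$ is a polynomial, and $g$ is analytic in $\tau$ and regular in $x^F$. Expanding in $\tau$, we get
$$
f=\sum\nolimits_\zeta e^{\la\zeta,x_F\ra}f_{F,\zeta}(x),
$$
where $f_{F,\zeta}$ is polynomial in $x_F$.

Call $\zeta$ an {\it $F$-exponent} if $f_{F,\zeta}\ne0$. Call it {\it leading} if no other $F$-exponent is obtained by adding projections of the $\alpha_j$ to it. For $F=C$ we speak simply of {\it exponents}. The $F$-exponents are their projections, and $f_{F,\zeta}$ collects the corresponding terms. We need three facts.

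\smallskip
(A) Let $D^F_q$ be the operators of $R_F$, indexed by the $W_F$-invariant polynomials $q$ on $\fa$. Along $F$ the operator $D_p$ tends to $D_p^F$. Indeed, the difference of the limit and $D_p^F$ commutes with the Hamiltonian of $R_F$ and has no constant term in $C$. Its first term $e^{-\kappa}r(\partial)$, $\kappa\neq0$, would commute with $\Delta$, which is impossible.

So for a leading $\zeta$, the function $g=e^\zeta f_{F,\zeta}$ satisfies $D_p^Fg=p(\lambda)g$. It generates a finite-dimensional module over the $D_q^F$. Hence, for some $q$,
\begin{equation}
0\ne D_q^Fg=a(x^F)e^\zeta,\qquad a\in\cE_F(\mu^F),\quad \mu\in W\lambda,\quad\mu_F=\zeta.\tag{2.3}
\end{equation}
Suppose that the points $\mu\in W\lambda$ with $\mu_F=\zeta$ form one $W_F$-orbit and have stabilizers in $W_F$. Then $\fa_{\mathbb C}/W_F\to\fa_{\mathbb C}/W$ is unramified there, and we can take $q=1$. In particular, leading exponents in a chamber belong to $W\lambda$.

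\smallskip
(B) In the coordinates $e^{-\alpha_j}$ the closure of $C$ is a compact cube. So the local expansions give
$$
|f(x)|\le {\rm const}\,(1+|x|)^d\max\nolimits_\mu e^{\Re\la\mu,x\ra},\qquad x\in C,
$$
where $\mu$ runs over the exponents. Combining this with the expansions along edges, we get the following criterion: $f\in L^2$ if and only if $\Re\mu<0$ on $\ov C\setminus0$, for all chambers $C$ and all exponents $\mu$. If $f$ is polynomially bounded, then $\Re\mu\le0$ on $\ov C$. In the latter situation we call $f$ {\it tempered}.

\smallskip
(C) On a ray $x+t\xi$ with $x\in C$, $\xi\in\ov C$, the matrix in (2.2) converges exponentially to a matrix with eigenvalues $\la v\lambda,\xi\ra$, $v\in W$. The limit is semisimple if the stabilizer of $\lambda$ is trivial.

Suppose that no eigenvalue has real part $r$. By the stable subspace theorem with parameters, the solutions that are $O(e^{rt})$ form a holomorphic subbundle. Its rank is the number of eigenvalues to the left of $r$. If among these there is a single rightmost value $s$, semisimple and of constant multiplicity, then $\lim e^{-st}Y$ is holomorphic on the subbundle.

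\punkt{2.3. Rank one.}
Let $R=A_1$, $t=\la\alpha,x\ra$, $z=\lambda_\alpha\notin\Z$, and $\bc(z)=\Gamma(z)/\Gamma(z+k)$. For generic $z$, and for all nonreal $z$, write the two leading terms of $f\in\cE(\lambda)$ at $t\to\pm\infty$ as
$$
b_\pm(z)\bc(z)e^{z|t|/2},\qquad b_\pm(-z)\bc(-z)e^{-z|t|/2}.
$$
The Gauss connection formulas give
\begin{equation}
b_\pm(-z)=b_\pm(z),\qquad\text{resp.}\qquad
b_\pm(-z)=\frac{b_\pm(z)\sin\pi k-b_\mp(z)\sin\pi z}{\sin\pi(k-z)},\tag{2.4}
\end{equation}
for a compact, resp.\ noncompact, root.

In the compact case there are no discrete parameters. In the noncompact case they are the positive numbers among $z=k-1,k-2,\dots$, and each is simple. This is the classical P\"oschl--Teller spectrum, cf.\ \cite{Ner}, Theorem 1.2.

\punkt{2.4. Proof of Proposition 1.1.}
Let $\lambda$, $\nu$, $F$ be as in 1.3. If $\mu\in W\lambda$ and $\Im\mu_F=\nu$, then $\Im\mu=\nu$, by comparison of lengths. So $\mu\in W_F\lambda$. Thus $i\nu$ is the only possible leading $F$-exponent with imaginary part $\nu$, and $f_\nu=f_{F,i\nu}\in\cE_F(\Re\lambda)$ by (A).

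By Lemma 2.1, the space of possible outgoing waves has dimension
$$
\sum\nolimits_{\nu'\in W\nu\cap\ov X}|W_{\nu'}:W_{\nu'}\cap W_\epsilon|=|W:W_\epsilon|=\dim\cE(\lambda).
$$
It remains to show that $f\ne0$ has a nonzero outgoing wave.

Consider the pairs $(C,\nu')$ such that $f$ has an exponent in $C$ with imaginary part $\nu'$. Choose a pair with maximal $\la\nu',\rho_C\ra$, where $\rho_C$ is the half-sum of the roots positive on $C$. Suppose that $\la\nu',\alpha\ra<0$ for a simple root $\alpha$ of $C$.

Apply (2.3) to the wall of $C$ in $\alpha^\perp$, with $\Im\zeta$ equal to the projection of $\nu'$. We get a nonzero eigenfunction of rank one with a nonreal parameter. By (2.4), each of its two leading exponents occurs at one end at least. So $(C,s_\alpha\nu')$ or $(s_\alpha C,\nu')$ is among our pairs. Both contradict maximality.

Hence $\nu'\in\ov C$, and $f_{\nu'}\ne0$. By $W_\epsilon$-invariance we can move $\nu'$ into $\ov X$. \hfill$\square$

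\punkt{2.5. A Langlands lemma.}
Let $\lambda$ be real. An exponent in $C$ is {\it extreme} if it maximizes $\la\cdot,\eta\ra$ among the exponents, for some $\eta\in C$ that separates the points of $W\lambda$.

\smallskip
{\sc Lemma 2.2.} {\it Let $\lambda$ be real and $0\ne f\in\cE(\lambda)$. There are a chamber $C$, a face $F\subset\ov C$ and an extreme exponent $\mu$ in $C$ such that $\mu_F\in\ov F$ and $R_F$ has a discrete eigenfunction. If $F=\{0\}$, then $f\in L^2$. If $f$ is tempered, then $\lambda$ is conjugate to a discrete parameter of $R_F$.}

\smallskip
{\sc Proof.} For an exponent $\mu$ in $C$, let $\nu$ be the point of $\ov C$ nearest to $\mu$. Then
$$
\mu=\nu-\sum\nolimits_{\alpha\in I}c_\alpha\alpha,\qquad c_\alpha>0,
$$
where $I$ is a set of simple roots of $C$ orthogonal to $\nu$. Choose $(C,\mu)$ with maximal $|\nu|$, and then with minimal $|I|$. The maximum exists, since it is attained on the finite set of leading exponents. Let $F$ be the face of $C$ for which $I$ is a base of $R_F$. Then $\mu_F=\nu\in\ov F$.

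Let $\mu'$ be an exponent in a chamber adjacent to $F$, with $\la\mu',\nu\ra\ge|\nu|^2$. Then $|\nu|^2\le\la\nu',\nu\ra$ and $|\nu'|\le|\nu|$, so $\nu'=\nu$. Hence $\mu'-\nu\le0$ on $F$. If $\mu'_F=\nu$, then $I'\subset R_F$, and $I'$ is a base of $R_F$ by minimality.

Thus $\nu$ is a leading $F$-exponent, and all exponents of $f_{F,\nu}$ satisfy the criterion (B) for $R_F$. So the function $a$ in (2.3) is a discrete eigenfunction. If $f$ is tempered, then $\nu=0$, and the parameter of $a$ lies in $W\lambda$.

Finally, take $\eta=\nu+t\eta_1+t^2\eta_2$, with $\eta_1\in F$, generic $\eta_2\in C$ and small $t>0$. The corresponding extreme exponent also has projection $\nu$. \hfill$\square$

\sect{\S3. Proof of the Plancherel formula.}

\punkt{3.1. Self-adjointness.}
On each sheet of $\widetilde X$, let $\delta_0=\prod|\la\alpha,x\ra|^{k_\alpha}$, the product over the compact positive roots. Let $T^0_\xi$ be the rational Dunkl operators of these roots, conjugated by $\delta_0$.

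We use the following facts from \cite{Jeu}. The Dunkl transform is unitary, preserves the Schwartz space, and turns $T^0_\xi$ into multiplication by $i\la\cdot,\xi\ra$. The $x$-derivatives of its kernel are bounded by polynomials in the dual variable, uniformly in real $x$.

Let $\cH^j$ be the Sobolev spaces defined by the $T^0_\xi$. It follows that $\delta\,C_c^\infty$ is dense in $\cH^j$. It also follows that each derivative of $\psi/\delta_0$ is uniformly bounded by some norm $\|\psi\|_{\cH^j}$.

By the Leibniz rule, $\cH^j$ is stable under multiplication by the class $C_b^\infty$ of functions with all derivatives bounded. We have $T_\xi-T^0_\xi=\sum b_\alpha s_\alpha$ with $b_\alpha\in C_b^\infty$. On invariants, $H+\sum(T^0_j)^2$ is a real potential from $C_b^\infty$. So $H$ is self-adjoint and bounded below, the domain of $H^j$ is the invariant part of $\cH^{2j}$, and $D_p$ maps $\cH^{j+\deg p}$ to $\cH^j$.

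The operators $S_\xi$ are skew-symmetric. Hence $T_\xi^*=-w_0T_{w_0\xi}w_0$, where $w_0$ is the longest element of $W$. So $D_p$ is symmetric if $p(\lambda)=\ov{p(-\ov\lambda)}$. For large $c$ and $j$, the operators $D_p(H+c)^{-j}$ are then bounded and self-adjoint, and they commute with each other and with $H$. This proves Theorem 1.3a.

The joint spectrum lies in the set $\Sigma\simeq\R^{\dim\fa}$ of Hermitian points of $\fa_{\mathbb C}/W$. If $\psi$ is regular and $\psi,D_p\psi\in L^2$, then $\psi$ belongs to the domain of $D_p$. So a discrete parameter is Hermitian. It is real, since otherwise Proposition 1.1 gives an $F$-exponent $i\nu\neq0$, contrary to (B).

\punkt{3.2. Generalized eigenfunctions.}
Write $L^2(X)=\int^\oplus\cH_\lambda\,d\varrho(\lambda)$. Consider the spectral subspace of a bounded set. By 3.1, on this subspace the values of each derivative of $\psi/\delta_0$ are uniformly bounded functionals. So $\psi\mapsto\psi/\delta_0$ is an injective Hilbert--Schmidt map into each ordinary Sobolev space with weight $(1+|x|)^{-\dim\fa-1}$.

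We apply the Gelfand--Kostyuchenko theorem (see \cite{Ber}). For almost all $\lambda$ it identifies $\cH_\lambda$ with a space of polynomially bounded elements of $\cE(\lambda)$, in such a way that
\begin{equation}
\bigl(\psi(\lambda),f\bigr)_{\cH_\lambda}=\int_X\psi\,\ov f\,dx,\qquad f\in\cH_\lambda,\tag{3.1}
\end{equation}
for compactly supported $\psi$.

By Lemma 2.2, only countably many real $\lambda$ have a tempered eigenfunction. Hence {\it the spectral subspace of real parameters is the closed span of the discrete eigenfunctions.} This is the term $F=\{0\}$ of Theorem 1.3b. The same statement holds for each $R_F$.

\punkt{3.3. Wave operators.}
Fix a nonreal $\lambda^0\in\Sigma$. Let $\nu_1,\dots,\nu_r$ be the points of $W\Im\lambda^0\cap\ov X$, and let $F_j\ni\nu_j$ be their faces. Fix $j$, and write $F=F_j$, $X_F=X^F\times\fa_F$. Define $U_t:L^2(X_F)\to L^2(X)$ by $U_tg(x)=g(x-t\nu_j)$. Then $\|U_tg\|\to\|g\|$ as $t\to+\infty$.

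Let $g$ be compactly supported and regular for $R_F$. For large $t$, the function $U_tg$ is regular on $X$. By (2.1), the function $\delta_0^{-1}U_t^{-1}D_pU_tg$, with $\delta_0$ taken for $R_F$, has fixed compact support. It is smooth in $x$ and in the parameters $e^{-t\la\alpha,\nu_j\ra}$, where $\la\alpha,\nu_j\ra>0$. Therefore, by (A),
\begin{equation}
\|D_pU_tg-U_tD^F_pg\|=O(e^{-ct}),\qquad c>0.\tag{3.2}
\end{equation}
Such $g$ form a core for $D_p^F$. Passing to resolvents and using the Stone--Weierstrass theorem, we get
\begin{equation}
\phi(D)U_tg-U_t\phi(D^F)g\to0,\qquad \phi\in C_0(\Sigma),\quad g\in L^2(X_F).\tag{3.3}
\end{equation}

Consider the polynomial
$$
\chi(\lambda,s)=\prod\nolimits_{\nu\in W\nu_1}(s-\la\lambda,\nu\ra),
$$
which is $W$-invariant in $\lambda$. For $\lambda$ in a small neighbourhood $O\subset\Sigma$ of $\lambda^0$, it has a unique root $\ell(\lambda)$ with maximal imaginary part. This root is simple. It is purely imaginary, because the set of roots is symmetric under $s\mapsto-\ov s$. Put
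$$
\Pi(\lambda,s)=\frac{\chi(\lambda,s)}{(s-\ell(\lambda))\,\chi'_s(\lambda,\ell(\lambda))}.
$$
Let $\pi_j$ be the spectral projection in $L^2(X_F)$ onto the parameters $\mu$ with $W\mu\in O$ and $\la\mu,\nu_j\ra=\ell(\mu)$.

For $\phi\in C_c(O)$ and a compactly supported regular $g$, put
$$
v(t)=\phi(D)\,\Pi(D,-\partial_t)\,U_tg.
$$
We have $-\partial_tU_t=U_t\partial_{\nu_j}$ and $\chi(D^F,\partial_{\nu_j})=0$. So (3.2) gives $(\partial_t+\ell(D))v=O(e^{-ct})$. Hence $e^{t\ell(D)}v(t)$ converges; here we put $\ell=0$ outside $O$. By (3.3), $v(t)-U_t\phi(D^F)\pi_jg\to0$. Therefore the strong limit
$$
\Omega_j=\lim_{t\to+\infty}e^{t\ell(D)}U_t
$$
exists on the range of $\pi_j$.

It is an isometry, and it intertwines $D^F_p$ with $D_p$. The ranges of different $\Omega_j$ are orthogonal, since the factor $e^{t\ell(D)}$ is the same for all $j$, while the shifts go in different directions.

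\punkt{3.4. Completeness.}
Let $S$ be the set of $\lambda\in O$ with $\Im\lambda\in WF_1$. Countably many such sets cover the nonreal part of $\Sigma$. For $\lambda\in S$, the set $W\Im\lambda\cap\ov X$ has one point in each $F_j$. Let $\nu$ be the point in $F=F_j$. Then $\ell(\lambda)=i\la\nu,\nu_j\ra$. We claim that, for almost all $\lambda\in S$ and all $f\in\cH_\lambda$,
\begin{equation}
\bigl((\Omega_j\phi(D^F)\pi_jg)(\lambda),\,f\bigr)_{\cH_\lambda}=\phi(\lambda)\int_{X_F}g\;\ov{f_\nu\,e^{i\nu}}\,dx.\tag{3.4}
\end{equation}
Indeed, along a subsequence $e^{t\ell(D)}v(t)$ converges in almost every fibre. By (3.1), the left side is thus the limit of
$$
\phi(\lambda)\,e^{t\ell(\lambda)}\,\Pi(\lambda,-\partial_t)\int_{X_F}g(x)\,\ov{f(x+t\nu_j)}\,dx.
$$
Since $f$ is tempered, the integral is an exponential polynomial plus a term that decays exponentially with its derivatives. The polynomial comes from leading $F$-exponents, so it is annihilated by $\chi(\lambda,-\partial_t)$. The operator $\Pi$ extracts its component $e^{-t\ell(\lambda)}$. This component comes from the exponent $i\nu$ alone, which proves (3.4).

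Let $\psi$ have spectrum in $S$ and be orthogonal to the ranges of all $\Omega_j$. These ranges are invariant under the spectral projections, so the orthogonality holds in almost every fibre. Use (3.4) for a countable dense set of $\phi$ and $g$. It shows that all outgoing waves of $\psi(\lambda)$ vanish. By Proposition 1.1, $\psi=0$. So $\bigoplus\Omega_j$ is unitary over $S$.

The part of the range of $\pi_j$ over $S$ consists of the parameters $\mu$ with $W\mu\in O$, $\Im\mu\in F_j$. For these, $\mu^F$ is real. By 3.2 and the Fourier transform on $\fa_F$, this part has the spectral decomposition with orthonormal fibre bases $a\,e^{i\nu}$, $a\in B_F$, and measure $(2\pi)^{-\dim F}d\nu$.

Transfer this decomposition to $L^2(X)$ by $\bigoplus\Omega_j$, and use it in 3.2. Then (3.4) says that the eigenfunction corresponding to $a\,e^{i\nu}$ has outgoing wave $a$ at $\nu$, and no other outgoing waves in $\ov X$. So it is $E(a,\nu)$, and (3.1) becomes Theorem 1.3b. \hfill$\square$

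\sect{\S4. Translation of parameters.}

\punkt{4.1. Harish-Chandra series.}
Let $\cV(\lambda,k)$ be the space of holomorphic solutions of (1.1), for the trivial signature, in the tube $C_++i\fa$. These spaces form a holomorphic bundle of rank $|W|$. We regard $f\in\cE(\lambda)$ as a collection of elements $f_w\in\cV$, defined by
$$
f(wx)=f_w(x+\pi i\,w^{-1}y),\qquad x\in C_+,\ w\in W.
$$
Let $\Phi(\mu)=e^\mu+\dots$ be the Harish-Chandra series, and put
$$
\widetilde\Phi(\mu)=\bc(\mu)\Phi(\mu),\qquad \bc(\mu)=\prod_{\alpha>0}\frac{\Gamma(\mu_\alpha)}{\Gamma(\mu_\alpha+k_\alpha)}.
$$
We use the following facts (\cite{HS}, Part I, Chapter 4).

-- The poles of $\Phi(\mu)$ are simple and lie on the hyperplanes $\mu_\alpha=1,2,\dots$, with $\alpha>0$.

-- If no $\lambda_\alpha$ is an integer, the $\Phi(v\lambda)$, $v\in W$, form a basis of $\cV$.

-- The sum $\sum_v\widetilde\Phi(v\lambda)$ is entire in $(\lambda,k)$. It is a multiple of $\delta$ times the hypergeometric function.

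Consider a generic point $(\lambda,k)$ of a hyperplane $\lambda_\alpha=n\in\Z$. Exponents from different pairs $\{v,vs_\alpha\}$ are incongruent modulo $Q$, so the monodromy separates these pairs. Hence the sections
\begin{equation}
\widetilde\Phi(v\lambda)+\widetilde\Phi(vs_\alpha\lambda),\qquad
\sin(2\pi\lambda_\alpha)\bigl(\widetilde\Phi(v\lambda)-\widetilde\Phi(vs_\alpha\lambda)\bigr)\tag{4.1}
\end{equation}
are holomorphic there. They form a local frame. Indeed, for $n\ne0$ their leading exponents are the higher and the lower of $v\lambda$, $vs_\alpha\lambda$. For $n=0$ their leading terms are $e^{v\lambda}$ times polynomials of degrees 1 and 0.

For generic $(\lambda,k)$, define the coefficients $b(w,v)$ of $f\in\cE(\lambda)$ by
$$
f(wx)=\sum\nolimits_vb(w,v)\,\bc(v\lambda)\bigl(e^{\la v\lambda,x\ra}+\dots\bigr),\qquad x\in C_+.
$$
They are invariant under $w\mapsto uw$, $u\in W_\epsilon$. Let $\alpha$ be simple, $s=s_\alpha$, $z=(v\lambda)_\alpha$. By (A) and (2.4),
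\begin{equation}
b(w,sv)=\begin{cases}b(w,v),&\epsilon(w\alpha)=1,\\[1mm]
\dfrac{b(w,v)\sin\pi k_\alpha-b(ws,v)\sin\pi z}{\sin\pi(k_\alpha-z)},&\epsilon(w\alpha)=-1\end{cases}\tag{4.2}
\end{equation}
(cf.\ \cite{OSh}). These conditions determine $b$ from $b(\cdot,1)$. So their solution space has dimension at most $|W:W_\epsilon|$, and by Lemma 2.1 they characterize $\cE(\lambda)$.

\punkt{4.2. Translations.}
Call $(\lambda,k)$ and $(\lambda',k')$ {\it congruent} if $\lambda'-\lambda\in P$ and all $k'_\alpha-k_\alpha$ are even integers. We always assume that $k,k'$ are positive. Fix these differences and let $(\lambda,k)$ vary. Define a meromorphic bundle map
$$
J:\cV(\lambda,k)\to\cV(\lambda',k'),\qquad \widetilde\Phi(v\lambda,k)\mapsto\widetilde\Phi(v\lambda',k').
$$
A {\it translation} is a product of $J$ and a meromorphic function of the parameters, provided this product is holomorphic at the point considered. Put
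$$
N(\lambda,k)=\{\alpha\in R:\ \lambda_\alpha-k_\alpha\in\{0,1,2,\dots\}\}.
$$

{\sc Lemma 4.1.} a) {\it If $N(\lambda,k)=N(\lambda',k')$, then $J$ is holomorphic and invertible at $(\lambda,k)$. If moreover $k'=k$, $\lambda'=s_\alpha\lambda$ and $\lambda_\alpha\in\Z$, then $J$ is the identity at this point.}

b) {\it A translation, applied to all $f_w$, maps $\cE(\lambda,k)$ to $\cE(\lambda',k')$.}

\smallskip
{\sc Proof.} a) By Hartogs' theorem, it suffices to consider generic points of the hyperplanes $\lambda_\alpha-k_\alpha\in\Z$ and $\lambda_\alpha\in\Z$ through our point.

On a hyperplane of the first kind, $J$ is diagonal in the bases $\Phi$, with entries $\bc(v\lambda',k')/\bc(v\lambda,k)$. The denominator has a simple zero exactly when $\alpha\in N$ and $v\alpha<0$. The same is true for the numerator.

On a hyperplane of the second kind, $J$ takes the frame (4.1) to the same frame at $(\lambda',k')$. The expressions (4.1) are invariant under $\lambda\mapsto s_\alpha\lambda$, and this gives the last assertion.

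b) By continuity we may take generic parameters. The map $J$ multiplies $b(w,v)$ by $e^{\pi i\la wv(\lambda'-\lambda),y\ra}$. This factor is invariant under $w\mapsto uw$, $u\in W_\epsilon$. In (4.2), let $z$ change by $n\in\Z$. The factors for $(w,sv)$ and $(ws,v)$ differ from the factor for $(w,v)$ by $\epsilon(w\alpha)^n$. So (4.2) is preserved. \hfill$\square$

\punkt{4.3. Exponents of a translate.}

\smallskip
{\sc Lemma 4.2.} {\it Let $f$ be a discrete eigenfunction with parameter $\lambda\in\ov C_+$. Let $f'$ be its translate with parameter $\lambda'\in C_+$. If $v\lambda'$ is an extreme exponent of some $f'_w$, then $\la v\lambda,\xi\ra<0$ for all $\xi\in\ov C_+\setminus0$.}

\smallskip
{\sc Proof.} Fix $\xi$, and let $\Theta=\{v:\la v\lambda,\xi\ra<0\}$. The function $f_w$ decays exponentially in the direction $\xi$. By (C), it lies in a subbundle whose generic fibre is spanned by the $\Phi(v\lambda)$, $v\in\Theta$. So $f'_w$ is the value of a holomorphic section that lies generically in the span of the $\Phi(v\lambda')$, $v\in\Theta$.

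Consider $\Xi=\bigwedge_{v\in\Theta}\Phi(v\lambda')$. If $\Theta$ contains the higher member of a pair $\{v,vs_\alpha\}$, then it contains the lower one, since $\lambda$ and $\lambda'$ are both dominant. By 4.1, a pole of the higher series is removed by adding a multiple of the lower one, and the lower one is holomorphic. So $\Xi$ has no poles in codimension one, and is holomorphic near $(\lambda',k')$.

Let $\eta$ be the vector that defines the extreme exponent, and order $W$ by $\la v\lambda',\eta\ra$. By (C), there is a holomorphic frame $\Psi_v$ with asymptotics $e^{v\lambda'}$ in the direction $\eta$. It is unitriangular with respect to the $\Phi(v\lambda')$. Hence $\Xi$ equals $\bigwedge_{v\in\Theta}\Psi_v$ plus products with lower indices.

So $\Xi\ne0$ at our point, and the subspace defined by $\Xi$ has a basis of vectors $\Psi_v+(\text{lower terms})$, $v\in\Theta$. This subspace contains $f'_w$. Thus its extreme exponent lies in $\Theta\lambda'$. \hfill$\square$

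\punkt{4.4. End of the proof of Theorem 1.2.}

\smallskip
{\sc Proposition 4.3.} {\it If a discrete eigenfunction exists, then $-1\in W$. Every nonzero translate $f'$ as in Lemma 4.2 is a discrete eigenfunction.}

\smallskip
{\sc Proof.} We use induction on the rank. Since $\lambda$ is real and Hermitian, $w_0\lambda=-\lambda$. Apply Lemma 2.2 to $f'$, and move the chamber to $C_+$. We get a face $F$ and an extreme exponent $v\lambda'$ with $\nu=(v\lambda')_F\in\ov F$.

Suppose $F\ne\{0\}$. By induction, $W_F$ contains an element $w_F$ that equals $-1$ on $\fa^F$. So $2\nu=v\lambda'+w_Fv\lambda'$. If $\nu\ne0$, then Lemma 4.2 gives
$$
0>2\la v\lambda,\nu\ra=\la\lambda,\lambda'\ra+\la v^{-1}w_Fv\lambda,\lambda'\ra\ge\la\lambda+w_0\lambda,\lambda'\ra=0,
$$
which is absurd. Hence $w_Fv\lambda'=-v\lambda'$, and so $w_0\lambda'=-\lambda'$. If $F=\{0\}$, then $f'$ is discrete, and again $w_0\lambda'=-\lambda'$.

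Now consider the cone of pairs $(\lambda',k')$ defined by the conditions
\begin{equation}
k'>0,\quad\lambda'\in C_+,\quad \lambda'_\alpha>k'_\alpha\ \text{ if }\lambda_\alpha\ge k_\alpha,\quad \lambda'_\alpha<k'_\alpha\ \text{ if }\lambda_\alpha<k_\alpha.\tag{4.3}
\end{equation}
It is open and nonempty. Every congruent pair in it has the same set $N$ as $(\lambda,k)$, so it carries a nonzero translate of $f$. These $\lambda'$ span $\fa$. Therefore $w_0=-1$.

Return to an arbitrary $f'$, and suppose $F\neq\{0\}$. The element $-w_F\in W$ fixes $v\lambda'$, whose stabilizer is trivial. So $w_F=-1$, a contradiction. Thus $F=\{0\}$ and $f'\in L^2$. \hfill$\square$

\sect{\S5. Discrete series for simply laced systems.}

We prove Theorem 1.4 by induction on the rank, for all $k$ at once. For a reducible system, the discrete eigenspaces are tensor products. The case $A_1$ is 2.3. By Theorem 1.2, it remains to consider $D_{2n}$ ($n\ge2$), $E_7$ and $E_8$.

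We normalize $|\alpha|^2=2$. The highest root $\theta$ is a fundamental weight, and the Coxeter number $h$ is even. For a root $\gamma$, the ray $\R_+\gamma$ is a face. Its root system $R^\gamma=R\cap\gamma^\perp$ is $A_1+D_{2n-2}$, $D_6$ or $E_7$ respectively, where $D_2=2A_1$.

\punkt{5.1. Two remarks on roots.}

\smallskip
{\sc Lemma 5.1.} a) {\it A root $\gamma$ such that $\epsilon$ is principal on $R^\gamma$ exists if and only if $\epsilon$ is principal. Such roots are noncompact and form one $W_\epsilon$-orbit.}

b) {\it We have $\varkappa_\theta=1$. Suppose that, for each simple root $\beta$, the projection of $\lambda$ to $\beta^\perp$ lies in $k\varkappa(R^\beta)+P(R^\beta)$. Then $\lambda\in k\varkappa+P$.}

\smallskip
{\sc Proof.} a) If $\epsilon=-1$ on all simple roots, we can take $\gamma=\theta$. Conversely, let $\gamma$ be given. After conjugation, $\gamma=\theta$, and $\epsilon=-1$ on all simple roots except perhaps the root $\alpha_0$ that is not orthogonal to $\theta$.

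The coefficient of $\alpha_0$ in $\theta$ is 2. So $\epsilon(\theta)=(-1)^{h-3}=-1$. Then $s_\theta$ changes the sign of $\epsilon(\alpha_0)$ and preserves the other signs. Hence $\epsilon$ is principal.

For a principal signature, the compact roots form $D_n+D_n$, $A_7$ or $D_8$. The noncompact roots are the weights of the product of the vector representations, of $\Lambda^4$, or of a half-spin representation. In each case they form one orbit.

b) The coefficients of $\theta$ give $\varkappa_\theta=1$, and $\varkappa$ restricts to $\varkappa(R^\theta)$. By induction, $\varkappa$ is the half-sum of Kostant's cascade $K$, that is, the cascade element of \cite{Pan}. The set $K$ is obtained by repeatedly taking a root of maximal height among the roots orthogonal to those already taken.

So for $\beta\in K$, the cascade of $R^\beta$ is $K\setminus\beta$, and $\varkappa$ restricts to $\varkappa(R^\beta)$. Therefore $\lambda_\alpha\in k\varkappa_\alpha+\Z$ for each root $\alpha$ orthogonal to a simple root from $K$.

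If $R\ne D_4$, then $K$ contains at least four simple roots, and every simple root is orthogonal to one of them. For $D_4$ this argument covers the three end nodes. Take for $\beta$ the branch node, and let $\alpha$ be the sum of $\beta$ and two end nodes. Then $\alpha\in R^\beta\simeq3A_1$, so $\lambda_\alpha\in k+\Z$. Since $\varkappa_\alpha=1$, the condition at the branch node follows. \hfill$\square$

\punkt{5.2. The difference equation.}
Let $J_\gamma$ be the map $J$ for $\lambda'=\lambda+\gamma$, $k'=k$. Put
$$
m=\sum_{\gamma\in R}\bigl(\epsilon(\gamma)e^\gamma-1\bigr),\qquad
V_\gamma(\lambda)=\frac{\lambda_\gamma+1+k}{\lambda_\gamma+1}\prod_{\la\alpha,\gamma\ra>0}\frac{\lambda_\alpha+k}{\lambda_\alpha}.
$$
For $\epsilon=1$, the hypergeometric function satisfies $mF_\lambda=\sum_\gamma V_\gamma(\lambda)(F_{\lambda+\gamma}-F_\lambda)$. This equation is due to Chalykh \cite{Cha}; see \cite{DE}, Section 3, the quasi-minuscule case. Separating the exponents modulo $Q$, we get it for each $\widetilde\Phi(v\lambda)$. So for each local section $f$ of $\cE$,
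\begin{equation}
mf=\sum\nolimits_{\gamma\in R}V_\gamma(\lambda)\,(J_\gamma f-f).\tag{5.1}
\end{equation}

Suppose that $\lambda+\gamma$ is not conjugate to $\lambda$ or to any other $\lambda+\gamma'$. Choose an invariant polynomial $p$, holomorphic in $\lambda$, that equals 1 at $\lambda+\gamma$ and 0 at these other points. Then
\begin{equation}
V_\gamma(\lambda)J_\gamma f=D_p(mf).\tag{5.2}
\end{equation}
Thus $V_\gamma J_\gamma$ is a translation. It raises exponents by at most the highest root of the chamber.

Next let $f$ and $g=J_\gamma f$ be discrete eigenfunctions. Suppose that, in (5.1) for $f$ and in (5.1) for $g$, all terms are finite and square integrable, and the parameters are pairwise nonconjugate. Then $V_\gamma(\lambda)\|g\|^2=(mf,g)=(f,mg)=V_{-\gamma}(\lambda+\gamma)\|f\|^2$. Hence
\begin{equation}
V_\gamma(\lambda)\,V_{-\gamma}(\lambda+\gamma)\ge0.\tag{5.3}
\end{equation}

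\punkt{5.3. Occupied cells.}
Until the end of 5.5, fix a discrete parameter $\lambda\in\ov C_+$ for the multiplicity $k$. The hyperplanes $\Lambda_\alpha=1$ cut $C_+$ into open {\it cells}.

For a pair $(\lambda',k')$ congruent to $(\lambda,k)$, the set $N(\lambda',k')$ depends only on the cell containing $\lambda'/k'$. By Lemma 4.1 and Proposition 4.3, the dimension of $\cE(\lambda',k')\cap L^2$ also depends only on this cell. Call the cell {\it occupied} if this dimension is positive. The cone (4.3) gives an occupied cell with the same set $N$ as $(\lambda,k)$.

For any $\Lambda\in\fa$ there are congruent pairs with $k'\to\infty$ and $\lambda'=k'\Lambda+O(1)$. We use such pairs repeatedly. The functions $V_\gamma$ are then taken with the multiplicity $k'$.

\smallskip
{\sc Lemma 5.2.} {\it Consider an occupied cell, and let $I$ be the set of roots with $\Lambda_\alpha>1$ on it.}

a) {\it The number $\sum_{\alpha\in I}\la\alpha,\gamma\ra$ is even for each root $\gamma$.}

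b) {\it The cell has a facet on a wall of $C_+$.}

\smallskip
{\sc Proof.} a) Take $\Lambda$ in the cell and $k'$ large. All parameters within a bounded distance of $\lambda'$ correspond to the same cell, so (5.3) applies. In the limit it gives
$$
\prod\nolimits_{\alpha>0}(1-\Lambda_\alpha^{-2})^{|\la\alpha,\gamma\ra|}>0.
$$
The negative bases correspond to $\alpha\notin I$. Since $\sum_{\alpha>0}\la\alpha,\gamma\ra$ is even, a) follows.

b) Each root has scalar product 1 with some other root. So, by a), two cells with a common facet cannot both be occupied.

Take a generic $\Lambda$ in the cell, so that every line $\Lambda+\R\gamma$ meets our hyperplanes and the walls of $C_+$ one at a time. Let $f$ be a discrete eigenfunction with parameter $\lambda'$, and let $v\lambda'$ be an extreme exponent of $f_1$. Put $\gamma=v^{-1}\theta$. Along a subsequence, $\gamma$ is constant. Since $\la\lambda',\gamma\ra=\la v\lambda',\theta\ra<0$, the ray $\Lambda+\R_+\gamma$ leaves $C_+$.

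In $mf_1$, the exponent $v\lambda'+\theta=v(\lambda'+\gamma)$ is the unique highest one in the same direction. By (5.2), it survives in $V_\gamma J_\gamma f_1$. So $V_\gamma J_\gamma f\neq0$, and this function is discrete by Proposition 4.3.

We can repeat this step along the ray, as long as we stay away from the walls of $C_+$. If the ray left the cell through a facet $\Lambda_\alpha=1$, the adjacent cell would be occupied. So it leaves through a wall of $C_+$. \hfill$\square$

\punkt{5.4. Eigenfunctions near a wall.}
Let an occupied cell have a facet in $\beta^\perp$, where $\beta$ is simple. Call the $W$-conjugates $\omega$ of the fundamental weights {\it edges}. Choose $\Lambda$ in the facet, outside all hyperplanes $\Lambda_\alpha=1$, $\alpha^\perp$, $\omega^\perp$ other than $\beta^\perp$. Choose $\lambda'=k'\Lambda+O(1)$ with
$$
z=\lambda'_\beta\in(1,2].
$$
For an edge $\omega$ and $v\in W$, we have
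\begin{equation}
\la v\lambda',\omega\ra=\pm z\ \text{ if }\omega=\pm v\beta,\qquad |\la v\lambda',\omega\ra|\ge ck'\ \text{ otherwise},\tag{5.4}
\end{equation}
with $c>0$. The set $N$ is the same for all congruent parameters within a bounded distance of $\lambda'$. So all the maps $J$ used below are isomorphisms.

Let $f$ be a discrete eigenfunction with parameter $\lambda'$. For a root $\gamma$ and $F=\R_+\gamma$, put $a_\gamma=f_{F,-z\gamma/2}$. By (A), this is an eigenfunction of $R^\gamma$, whose parameter corresponds to the projection of $\lambda'$ to $\beta^\perp$.

A closed chamber contains only one root. So on the other edges of a chamber adjacent to $F$, all exponents of $f$ are at most $-ck'$. By (B), $a_\gamma$ is square integrable.

\smallskip
{\sc Lemma 5.3.} {\it For large $k'$, some $a_\gamma$ is nonzero.}

\smallskip
{\sc Proof.} Suppose not. Then all exponents of $f$ are at most $-ck'$ on all edges of their chambers. Put $\lambda''=\lambda'-\beta$ and $g=J_{-\beta}f$. Two points within a bounded distance of $\lambda'$ can be conjugate only by $s_\beta$, and $z>1$. So (5.2) applies to $g$, and $V_{-\beta}(\lambda')\ne0$. Hence $g$ also decays at a rate proportional to $k'$, and $mg\in L^2$.

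\smallskip
{\it Case $z<2$.} Here $z\notin\Z$. So the terms of (5.1), for $f$ and for $g$, are finite and have distinct parameters. They are square integrable by (5.2). Thus $V_{-\beta}(\lambda')V_\beta(\lambda'')\ge0$ by (5.3).

In this product, the roots $\pm\beta$ contribute
$$
\frac{(k'-z)(k'+1-z)(k'+z-2)(k'+z-1)}{z\,(z-1)^2\,(z-2)}<0.
$$
The remaining factors tend to $\prod_{\la\alpha,\beta\ra=1}(1-\Lambda_\alpha^{-2})$. This is positive, because $\alpha$ and $\beta-\alpha$ give equal factors. We get a contradiction.

\smallskip
{\it Case $z=2$.} Now $s_\beta\lambda''=\lambda''$. By Lemma 4.1a, $J_{2\beta}$ is the identity at $\lambda''-\beta$. So $J_{-\beta}g=J_\beta g=f$.

Choose a real invariant polynomial $p$ with $p(\lambda')=0$ and $\partial_\beta p(\lambda')\ne0$. We also require that $p$ vanish to second order at $\lambda''$ and at all $\lambda''+\gamma$ with $\gamma\ne\pm\beta$. Extend $g$ to a section along the line $\lambda''+t\beta/2$, apply $D_p$ to (5.1), and let $t\to0$.

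All $V_\gamma$ have at most simple poles at $t=0$, so only the terms $\gamma=\pm\beta$ survive. The reflection $s_\beta$ interchanges their coefficients. Hence these coefficients have the same limit, which is nonzero. Thus $D_p(mg)=c_1f$ with $c_1\ne0$.

But $D_p$ is self-adjoint, since $-1\in W$. So $c_1\|f\|^2=(mg,D_pf)=0$, a contradiction. \hfill$\square$

\punkt{5.5. Necessity and uniqueness.}
Apply the induction hypothesis to the functions $a_\gamma$. By Lemmas 5.3 and 5.1a, the signature is principal. Moreover, $f$ is determined by one function $a_\gamma$, which lies in a one-dimensional space. Since $J$ is injective, this proves the uniqueness assertion at $\lambda$.

We also learn that the projection of $\lambda'$ to $\beta^\perp$ satisfies (iii) for $R^\beta$. In particular, $|\Lambda_\alpha|<1$ for $\alpha\in R^\beta$.

We claim that the set $I$ of our cell is empty. It is $s_\beta$-stable and contains no roots from $R^\beta\cup\{\pm\beta\}$. So $I=I_1\cup(I_1-\beta)$, where $\la\alpha,\beta\ra=1$ for $\alpha\in I_1$. By Lemma 5.2a, $|I_1|$ is even.

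Suppose that $\alpha\ne\alpha'$ belong to $I_1$. The vector $\alpha+\alpha'-\beta$ is orthogonal to $\beta$, so it lies in the root lattice of $R^\beta$. Its squared length is $2+2\la\alpha,\alpha'\ra\le4$. In a shortest representation as a sum of roots of $R^\beta$, all scalar products are nonnegative. So there are at most two summands, and the scalar product of the vector with $\Lambda$ is less than 2. But this product equals $\Lambda_\alpha+\Lambda_{\alpha'}>2$. The claim follows.

Thus the only occupied cell is the alcove $\Lambda_\theta<1$, and $N(\lambda,k)$ is empty. The alcove has a facet on every wall of $C_+$. So the above applies to every simple root $\beta$, and Lemma 5.1b gives $\lambda\in k\varkappa+P$. In particular, $\lambda_\theta\in k+\Z$. Since $N$ is empty, $\lambda_\theta<k$.

Finally, in 5.4 take for $f$ the translate of the original eigenfunction. Since some $a_\gamma\ne0$, some $f_w$ has an extreme exponent $v\lambda'$ with $v\beta=-\theta$; to see this, take $\eta$ close to $\theta$. Lemma 4.2 gives $0>\la v\lambda,\theta\ra=-\lambda_\beta$. So $\lambda\in C_+$, and (iii) is proved.

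\punkt{5.6. Existence.}
Let $\epsilon$ be principal. It suffices to find one discrete eigenfunction for one positive $k'\in k+2\Z$. Indeed, its parameter satisfies (iii) by 5.5. All pairs that satisfy (iii), with multiplicities in $k+2\Z$, are congruent and have empty $N$. So Lemma 4.1 and Proposition 4.3 then give all the required eigenfunctions.

Choose a simple root $\beta$, and a point $\Lambda$ of the facet $\beta^\perp$ of the alcove, generic as in 5.4. By induction, for large $k'$ the system $R^\beta$ with the principal signature has a discrete parameter $\lambda^0=k'\Lambda+O(1)$. Put
$$
\lambda(z)=\lambda^0+z\beta/2,\qquad z\in{\mathbb C},\quad|z|<4.
$$
The set $N$ is empty for all these parameters. The alternative (5.4) holds for them, with real parts in the second case.

Let $\cL(z)\subset\cE(\lambda(z))$ consist of the functions whose exponents have real part at most 5 on all edges of their chambers. By (C), $\cL(z)$ is the kernel of a matrix that is holomorphic in $z$. For $f\in\cL(z)$, $\Re z\ge0$, $z\ne0$, the coefficient of $e^{z\gamma/2}$ along $\R_+\gamma$ is a square integrable eigenfunction of $R^\gamma$, as in 5.4.

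For imaginary $z\ne0$, Proposition 1.1, Lemma 5.1a and the induction hypothesis now give $\dim\cL(z)\le1$. By Theorem 1.3, equality holds for almost all imaginary $z$. So $\cL(z)$ is a line outside a discrete set of $z$. These lines extend to a holomorphic line bundle $\cL_z\subset\cL(z)$ on the whole disk.

This bundle has the following properties. As spaces of functions, $\cL_{-z}=\cL_z$. For real $z$, the line $\cL_z$ is stable under complex conjugation, and $J_\beta$ is a real operator. Also $J_\beta\cL_z=\cL_{z+2}$ whenever both sides are defined. The last two properties follow from (5.2) and (5.4) for generic $z$, and then for all $z$ by continuity.

Choose a continuous nowhere vanishing real section $e(z)$ of this bundle on $[0,1]$. Extend it to $[-1,3]$ by
$$
e(-z)=e(z),\qquad e(z+2)=J_\beta\,e(z),\qquad -1\le z\le1.
$$
The extension is continuous at $z=1$, because $J_\beta$ is the identity at $z=-1$ by Lemma 4.1a.

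Fix a root $\gamma$ as in Lemma 5.1a, and a real discrete eigenfunction $a$ of $R^\gamma$ with parameter corresponding to $\lambda^0$. For $z>0$, the coefficient of $e^{z\gamma/2}$ in $e(z)$ along $\R_+\gamma$ equals $r(z)a$. The function $r$ is real, and it is continuous by (C).

Along this ray, the leading term of $m$ is $\epsilon(\gamma)e^\gamma=-e^\gamma$. Comparing the leading terms in (5.2) at $z=1/2$, we get
$$
V_\beta\bigl(\lambda(1/2)\bigr)\,r(5/2)=-r(1/2).
$$
In $V_\beta$, the factors that come from $\beta$ itself are positive. The remaining $2h-4$ roots form $h-2$ pairs $\{\alpha,\beta-\alpha\}$. The contribution of each pair tends to $1-\Lambda_\alpha^{-2}<0$. Since $h$ is even, $V_\beta>0$ for large $k'$. Hence $r(z_0)=0$ for some $z_0\in[1/2,5/2]$.

By Lemma 5.1a, the function $e(z_0)\ne0$ has no term $e^{z_0\gamma'/2}$ along any ray $\R_+\gamma'$, $\gamma'\in R$. By (5.4), all its leading exponents are therefore negative on the edges of their chambers. By (B), $e(z_0)\in L^2(X)$. Theorem 1.4 is proved. \hfill$\square$

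\end{document}
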